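\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\av}{\mathbf E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\VN}{\mathrm{VN}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tr}{\operatorname{tr}}
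\newcommand{\tl}{\tilde\lambda}
\newcommand{\trho}{\tilde\rho}
\newcommand{\vp}{\varepsilon}

\begin{document}

\title{Absence of Cartan subalgebras for lattices of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L10, 22D25, 22E40}

\begin{abstract}
We prove that the von Neumann algebra of a lattice in a semisimple Lie group has no Cartan subalgebra, whatever the rank. In particular this is so for $\SL_n(\ZZ)$, $n\ge3$. The result holds for all Zariski dense discrete subgroups of products of semisimple groups over local fields of characteristic zero. For each free ergodic compact action of such a group, the crossed product has a unique Cartan subalgebra up to unitary conjugacy. We obtain these results from a criterion for countable groups which needs no approximation property, and which is verified using the action on a flag manifold.
\end{abstract}

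\maketitle

\section{Introduction}

Consider a finite von Neumann algebra $\cM$ and a von Neumann subalgebra $\cA$, with normalizer
\begin{equation}
N(\cA)=\{u\in U(\cM): u\cA u^*=\cA\}.
\end{equation}
Dixmier \cite{Dix} sorted the maximal abelian self-adjoint subalgebras (masas) of $\cM$ by the size of $N(\cA)''$. At one extreme are the singular masas, for which $N(\cA)''=\cA$. At the other are the Cartan subalgebras, which are regular, meaning that $N(\cA)''=\cM$. A Cartan subalgebra exists precisely when $\cM$ comes from a measured equivalence relation, possibly twisted by a cocycle \cite{FM}. Robertson, Sinclair and Smith \cite{RSS} studied masas in $\VN(\Gamma)$ for lattices $\Gamma$ acting on symmetric spaces and euclidean buildings. They showed that the behaviour of flats at infinity forces suitable abelian subgroups to generate strongly singular masas. Here we use the geometry at infinity to restrict \emph{every} masa of $\VN(\Gamma)$, whether or not it comes from a subgroup. For lattices in semisimple groups, we show that the Cartan extreme never occurs.

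In rank one this is known. Voiculescu \cite{Voi} used free entropy to prove that free group factors have no Cartan subalgebra. Ozawa and Popa \cite{OP} found another proof, which also gave uniqueness of the Cartan subalgebra for profinite actions of free groups. Their method was extended to hyperbolic groups and rank one lattices by Chifan and Sinclair \cite{CS}, and to arbitrary actions of these groups and their products by Popa and Vaes \cite{PV}. It starts by deducing from weak amenability of $\Gamma$ that the normalizer acts on $\cA$ in a weakly compact way. Lattices in simple groups of higher rank are not weakly amenable, and $\SL_3(\ZZ)$ lacks even the weaker approximation property AP \cite{LdS}. Boutonnet, Ioana and Peterson \cite{BIP} proved that lattice factors have no \emph{weakly compact} Cartan subalgebra, with a corresponding uniqueness statement for compact actions. The problem of removing this hypothesis has remained open, already for $\SL_3(\ZZ)$; see \cite{BIP} and the survey \cite{Ioa}. The recent rigidity theorem for lattice factors in \cite{OAI} concerns their correspondences with other group factors, and is not used below.

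Our main results are Theorem~\ref{main} and Corollaries~\ref{nocartan} and~\ref{unique}. Let $\Gamma$ be a Zariski dense discrete subgroup of a finite product of semisimple groups over local fields of characteristic zero. We prove that \emph{$\VN(\Gamma)$ has no diffuse amenable regular subalgebra, and so has no Cartan subalgebra}. We also prove that \emph{$L^\infty(Y)$ is the only Cartan subalgebra of $L^\infty(Y)\rtimes\Gamma$, up to unitary conjugacy, whenever the action on $Y$ is free, ergodic and compact}. Besides lattices, this covers all finitely generated Zariski dense groups of matrices with algebraic entries in a connected semisimple group.

The proof compares two estimates for the growth of a regular amenable subalgebra $\cA$ with respect to word length in $\Gamma$. The first says, roughly, that exponentially many unitaries of $\cA$ can be detected by Fourier series of length $k$. The second says that the number is subexponential. The difficulty is that nothing is known about the decay of the Fourier coefficients of a normalizing unitary. Once such unitaries are replaced by finite Fourier series, a product of $k$ of them is no longer approximated. Positivity nevertheless preserves a correlation of size $(1-\delta)^k$, where $\delta$ is as small as we please, and this is enough.

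Section 2 fixes notation. Section 3 contains the first estimate (Proposition~\ref{lower}). It rests on a spectral gap, whose proof adapts the argument of \cite{BIP} against weak compactness, with the normal part of a bidual used as in \cite{BIP,DKP}. Section 4 contains the second estimate (Proposition~\ref{upper}) and the resulting criterion (Theorem~\ref{criterion}). There amenability provides an operator valued measure on a boundary of $\Gamma$, in the spirit of the central states of Boutonnet and Carderi \cite{BC}. Bounded overlap of shadows in the boundary, an idea going back to Sullivan \cite{Sul} and developed in higher rank by Quint \cite{Qui}, then gives an inequality resembling Haagerup's \cite{Haa}. In Section 5 we verify the criterion for subgroups of semisimple groups, and Section 6 gives the consequences and some examples.

Compactness of the action is used only through Lemma~\ref{coeff}. We have not been able to remove it, and uniqueness of the Cartan subalgebra for arbitrary free ergodic actions of higher rank lattices is not settled here.

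\section{Crossed products by compact actions}

Throughout the paper $\Gamma$ is a countable group with an ergodic measure preserving action on a standard probability space $Y$. The action is assumed to be \emph{compact}, that is, the finite dimensional invariant subspaces have dense span in $L^2(Y)$. Put $\cB=L^\infty(Y)$ and $\cM=\cB\rtimes\Gamma$, with canonical unitaries $u_g$ and trace $\tr$. The space $Y$ may be a point, and then $\cM=\VN(\Gamma)$.

Let $\cM_0$ be the span of the sets $u_gV$, where $g\in\Gamma$ and $V\subseteq L^2(Y)$ is finite dimensional and invariant. For a subset $F$ of a group or an algebra, $F^k$ denotes the set of products of $k$ elements of $F$.

\begin{lemma}\label{coeff}
\begin{enumerate}
\item[(i)] If $b_1,\dots,b_d$ is an orthonormal basis of an invariant subspace of $L^2(Y)$, then $\sum_j|b_j|^2=d$. Consequently $\cM_0$ is a weakly dense unital $*$-subalgebra of $\cM$.
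\item[(ii)] If $\cF\subseteq\cM_0$ is finite, then there are a finite set $F\subseteq\Gamma$, an integer $d$, and invariant subspaces $V_k$ with $\dim V_k\le(k+1)^d$, such that $\cF^k\subseteq\sum_{g\in F^k}u_gV_k$ for all $k\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\sum_j|b_j|^2$ does not depend on the basis. It is therefore invariant, hence constant. So the finite dimensional invariant subspaces consist of bounded functions. Their union is an invariant unital $*$-subalgebra of $\cB$ which is dense in $L^2(Y)$, and (i) follows. For (ii), choose $F$ and an invariant subspace $V$ of finite dimension $d$ with $\cF\subseteq\sum_{g\in F}u_gV$, and let $V_k$ be the span of $V^k$. The bound on its dimension holds because $\cB$ is abelian.
\end{proof}

For $y\in\cM$, let $\bar y$ denote $y^*$ viewed in the opposite algebra $\cM^{\op}$. The map $y\mapsto\bar y$ is conjugate linear and multiplicative. The algebraic tensor product $\cM\odot\cM^{\op}$ has a $*$-representation $\pi$ on $L^2(\cM)$, given by
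\begin{equation}
\pi(x\otimes\bar y)\zeta=x\zeta y^*.
\end{equation}
It also has the norm $\|\cdot\|_2$ defined by $\tr\otimes\tr$.

We recall Popa's intertwining theorem, \cite[Theorem 2.1]{Po2}, \cite[Appendix C]{Vae}. For von Neumann subalgebras $\cQ\subseteq q\cM q$ and $\cP\subseteq p\cM p$ the following are equivalent, and one writes $\cQ\prec\cP$ when they hold.
\begin{enumerate}
\item[(P1)] There are $n\ge1$, a normal $*$-homomorphism $\varphi:\cQ\to M_n(\cP)$, possibly not unital, and a nonzero partial isometry $\xi\in M_{1,n}(q\cM p)$, such that $x\xi=\xi\varphi(x)$ for $x\in\cQ$.
\item[(P2)] The space $qL^2(\cM)p$ contains a nonzero $\cQ$--$\cP$ subbimodule of finite dimension over $\cP$.
\item[(P3)] There is no sequence of unitaries $a_j\in\cQ$ with $\|\EE_{\cP}(x^*a_jy)\|_2\to0$ for all $x,y\in q\cM p$.
\end{enumerate}

In Sections 3 and 4 we work in the following situation. We have a nonzero projection $p\in\cM$, a von Neumann subalgebra $\cA\subseteq p\cM p$, and a group $\cG$ of unitaries of $p\cM p$ which normalizes $\cA$ and contains $U(\cA)$. We put $\cP=\cG''$, and suppose that $\VN(\Lambda)\prec\cP$ for a given subgroup $\Lambda$ of $\Gamma$. Thus
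\begin{equation}\label{xi}
u_s\xi=\xi\varphi(u_s),\qquad s\in\Lambda,
\end{equation}
with $\varphi$ and $\xi=(\xi_1,\dots,\xi_n)$ as in (P1). We also suppose that
\begin{equation}\label{support}
\text{no nonzero projection $p_0\in\cP'\cap p\cM p$ satisfies $\xi_ip_0=0$ for all $i$.}
\end{equation}
This can always be arranged by taking the largest such $p_0$ and multiplying $\cA$, $\cG$ and $\varphi$ by $p-p_0$. Doing so preserves amenability of $\cA$ and the relation $\cA\not\prec\cB$. For a regular subalgebra of $\cM$ one may simply take $p=1$, $n=1$ and $\xi=1$.

For a finite set $\cF$ of contractions in $\cM_0$, define
\begin{equation}
\cC(\cF,k)=\operatorname{conv}\{c\otimes\bar v: c\in\cF^k,\ v\in U(\cA)\}\subseteq\cM\odot\cA^{\op}.
\end{equation}
The symbol $\av$ denotes an average over a finite probability space, so a typical element of this set is written $\Phi=\av\,c\otimes\bar v$.

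\section{A spectral gap for the normalizer}

In this section we construct elements of $\cC(\cF,2k)$ which are exponentially small in $\|\cdot\|_2$, but whose images under $\pi$ are much larger. The hypothesis on the groups is a form of proper proximality \cite{BIP}.

\begin{enumerate}
\item[\textbf{(C1)}] There are a compact $\Gamma$-space $Z$ with no $\Lambda$-invariant probability measure, and probability measures $\nu_g$ on $Z$, $g\in\Gamma$, such that the function $g\mapsto\nu_{sgt}(f)-\nu_g(f\circ s)$ lies in $c_0(\Gamma)$ for all $s,t\in\Gamma$ and $f\in C(Z)$.
\end{enumerate}

Let $\cH=L^2(\cM)\otimes L^2(\cA^{\op})$, the completion of $\cM\odot\cA^{\op}$ for $\|\cdot\|_2$. On the first factor we have the operators $\lambda(x)\zeta=x\zeta$ and $\rho(x)\zeta=\zeta x^*$. We also let $f\in\ell^\infty(\Gamma)$ act there, as the scalar $f(g)$ on $u_gL^2(\cB)$. The projection given by the characteristic function of $F\subseteq\Gamma$ is denoted $e_F$. On the second factor, the group
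\[
\cG_2=\{(w_1,w_2)\in\cG\times\cG: w_1w_2^*\in\cA\}
\]
has the unitary representation $\sigma(w_1,w_2)\bar a=\overline{w_1aw_2^*}$.

A \emph{$\delta$-quadruple} is a tuple $q=(c_1,c_2,w_1,w_2)$, where $(w_1,w_2)\in\cG_2$ and the $c_j$ are contractions in $\cM_0$ with $\|c_j-w_j\|_2\le\delta$. Taking adjoints of all four entries gives another $\delta$-quadruple $q^*$. Put
\begin{equation}\label{Rq}
K_q=\tfrac12(c_1\otimes\bar w_1+c_2\otimes\bar w_2),\qquad
R_q=\frac14\sum_{i,j=1}^2\lambda(c_i)\rho(c_j)\sigma(w_i,w_j).
\end{equation}
Then $R_q$ is a contraction on $\cH$, its adjoint is $R_{q^*}$, and $R_q\Phi=K_q\Phi K_q^*$ for $\Phi\in\cM\odot\cA^{\op}$. The point of the next lemma is that its constant does not depend on $\delta$.

\begin{lemma}\label{gap}
Suppose that \textup{\textbf{(C1)}} holds and that $\cA\not\prec\cB$. For each $\delta>0$ there is a convex combination $R$ of operators $\frac12(R_q+R_q^*)$, formed from $\delta$-quadruples, such that $R\le\frac78$.
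\end{lemma}

\begin{proof}
Suppose not. Then these convex combinations avoid the open convex set of self-adjoint operators with spectrum in $(-\infty,\frac78)$. A functional separating the two sets is positive, since the second is stable under subtraction of positive operators. So there is a state $\phi$ on $B(\cH)$ with $\operatorname{Re}\phi(R_q)\ge\frac78$ for every $\delta$-quadruple. Each of the four terms in \eqref{Rq} is a contraction, and hence
\begin{equation}\label{half}
\operatorname{Re}\phi\big(\lambda(c_1)\rho(c_2)\sigma(w_1,w_2)\big)\ge\tfrac12.
\end{equation}
Let $\cK$ be the GNS space of $\phi$, with cyclic vector $\zeta_0$. We use the same symbols for operators on $\cH$ and their images on $\cK$.

\smallskip\noindent\emph{A fixed vector.}
Let $C$ be the norm closure of $\cM_0$. The inclusion $C\subseteq\cM$ identifies $\cM$ with a direct summand of $C^{**}$. Extend the actions $\lambda$ and $\rho$ of $C$ on $\cK$ normally to $C^{**}$, and restrict them to this summand. We obtain normal, possibly nonunital, $*$-homomorphisms $\tl:\cM\to\lambda(C)''$ and $\trho:\cM\to\rho(C)''$, the second being conjugate linear. Note that $\lambda(c)\tl(x)=\tl(cx)$ for $c\in C$ and $x\in\cM$. If $x\in\cM$ is a contraction, Kaplansky's theorem in $C^{**}$ gives a net of contractions $c_\iota\in\cM_0$ such that
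\begin{equation}\label{kap}
\|c_\iota-x\|_2\to0,\qquad \lambda(c_\iota)\to\tl(x),\quad \rho(c_\iota)\to\trho(x)\quad\text{strongly on }\cK.
\end{equation}
Put $\Pi(w_1,w_2)=\tl(w_1)\trho(w_2)\sigma(w_1,w_2)$. The three factors commute, so $\Pi$ is a unitary representation of $\cG_2$ on the range of the projection $\Pi(p,p)$. By \eqref{half} and \eqref{kap}, $\operatorname{Re}\langle\Pi(w_1,w_2)\zeta_0,\zeta_0\rangle\ge\frac12$ throughout $\cG_2$. The vector of least norm in the closed convex hull of $\Pi(\cG_2)\zeta_0$ is therefore nonzero, and it is fixed by $\Pi$.

Let $e$ be the supremum, on $\cK$, of the projections $e_F$ with $F$ finite. Its range is invariant under $\lambda(\cM_0)$, $\rho(\cM_0)$, $\sigma(\cG_2)$ and $\ell^\infty(\Gamma)$. So $e$ commutes with all of these, and hence with $\tl$, $\trho$ and $\Pi$. There is thus a $\Pi$-fixed unit vector $\zeta$ with either $e\zeta=\zeta$ or $e\zeta=0$. In both cases $\tl(p)\zeta=\trho(p)\zeta=\zeta$.

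\smallskip\noindent\emph{The case $e\zeta=\zeta$.}
Choose a finite set $F$ with $\|\zeta-e_F\zeta\|\le\frac14$. For $a\in U(\cA)$ we have $\langle\tl(a)\sigma(a,p)\zeta,\zeta\rangle=1$, and so $\|e_F\tl(a)e_F\zeta\|\ge\frac12$. For $c\in\cM_0$ there is the identity
\[
e_{\{g\}}\lambda(c)e_{\{h\}}=e_{\{g\}}\lambda\big(u_g\EE_{\cB}(u_g^*cu_h)u_h^*\big),
\]
which gives $\|e_F\lambda(c)e_F\zeta\|\le\sum_{g,h\in F}\|\tl(\EE_{\cB}(u_g^*cu_h)u_h^*)\zeta\|$. Letting $c$ tend to $a$ as in \eqref{kap}, we find that
\[
\sum_{g,h\in F}\big\|\tl\big(\EE_{\cB}(u_g^*au_h)u_h^*\big)\zeta\big\|\ge\tfrac12,\qquad a\in U(\cA).
\]
Since $\tl$ is normal, (P3) gives $\cA\prec\cB$, contrary to hypothesis.

\smallskip\noindent\emph{The case $e\zeta=0$.}
We restrict all operators to $(1-e)\cK$, on which $c_0(\Gamma)$ acts as zero. Let $\cN$ be the commutant there of $\rho(C)\cup\sigma(\cG_2)$. It contains $\lambda(C)$ and $\tl(\cM)$. For $f\in C(Z)$ define $\hat f\in\ell^\infty(\Gamma)$ by $\hat f(g)=\nu_g(f)$. This operator commutes with $\rho(\cB)$, and \textbf{(C1)} shows that on $(1-e)\cK$ it commutes with each $\rho(u_t)$. Thus $\hat f\in\cN$. Condition \textbf{(C1)} also gives
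\begin{equation}\label{cov}
\lambda(u_s)^*\hat f\lambda(u_s)=\widehat{f\circ s},\qquad s\in\Gamma.
\end{equation}

Let $\omega$ be the vector state of $\zeta$ on $\cN$. For $w\in\cG$ the operator $W=\trho(w)\sigma(w,w)$ commutes with $\cN$, and satisfies $W\zeta=\tl(w)^*\zeta$ and $W^*\zeta=\tl(w)\zeta$. Hence, for $x\in\cN$,
\[
\omega(x\tl(w))=\langle xW^*\zeta,\zeta\rangle=\langle x\zeta,W\zeta\rangle=\omega(\tl(w)x).
\]
By linearity and normality, $\omega(x\tl(y))=\omega(\tl(y)x)$ for all $y\in\cP$. Now define
\[
\psi(x)=\sum_{i=1}^n\omega\big(\tl(\xi_i)^*x\tl(\xi_i)\big),\qquad x\in\cN.
\]
The normal state $\omega\circ\tl$ on $\cM$ is centralized by $\cP$, so its support lies in $\cP'\cap p\cM p$. Thus $\psi(1)>0$, by \eqref{support}. If $s\in\Lambda$ and $\varphi(u_s)=(y_{ji})$, then \eqref{xi} gives
\[
\psi\big(\lambda(u_s)^*x\lambda(u_s)\big)
=\sum_{i,j,j'}\omega\big(\tl(\xi_j)^*x\tl(\xi_{j'}y_{j'i}y_{ji}^*)\big)=\psi(x),
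\]
because $\xi\varphi(u_s)\varphi(u_s)^*=\xi$. By \eqref{cov}, the functional $f\mapsto\psi(\hat f)/\psi(1)$ is a $\Lambda$-invariant probability measure on $Z$. This contradicts \textbf{(C1)}.
\end{proof}

\begin{proposition}\label{lower}
Suppose that \textup{\textbf{(C1)}} holds and that $\cA\not\prec\cB$. For each $\delta\in(0,1)$ there are a finite set $\cF$ of contractions in $\cM_0$ and elements $\Phi_k\in\cC(\cF,2k)$, $k\ge1$, such that $\|\Phi_k\|_2\le(15/16)^k$, the operators $\pi(\Phi_k)$ are positive, and
\begin{equation}\label{signal}
\langle\pi(\Phi_k)\zeta,\zeta\rangle^{1/2}\ge(1-\delta)^k\big(|\langle\zeta,p\rangle|-\delta\|\zeta\|_2\big),\qquad\zeta\in L^2(\cM).
\end{equation}
\end{proposition}

\begin{proof}
Lemma~\ref{gap} gives a random $\delta^2$-quadruple $q$, taking finitely many values and having the same distribution as $q^*$, such that $R=\av R_q\le\frac78$. Let $K$ be $1\otimes\bar p$ with probability $\frac12$, and $K_q$ otherwise. With independent copies $K_1,\dots,K_k$ of $K$, put
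\[
\Phi_k=\av\,K_1\cdots K_kK_k^*\cdots K_1^*=\Big(\frac{1+R}2\Big)^k(1\otimes\bar p).
\]
Since $0\le\frac12(1+R)\le\frac{15}{16}$, the bound on $\|\Phi_k\|_2$ holds. Let $\cF$ consist of $1$ and the contractions $c_j$ occurring in the values of $q$. As $w_ivw_j^*\in U(\cA)$ for $v\in U(\cA)$, induction shows that $\Phi_k\in\cC(\cF,2k)$.

The operator $H=\av\,\pi(K)$ is a self-adjoint contraction on $L^2(\cM)$. From $\pi(K_q)p=\frac12(c_1w_1^*+c_2w_2^*)$ we get $\|Hp-p\|_2\le\delta^2$. So the spectral projection $E$ of $H$ for $[1-\delta,1]$ satisfies $\|p-Ep\|_2\le\delta$. By convexity and independence,
\[
\langle\pi(\Phi_k)\zeta,\zeta\rangle=\av\,\|\pi(K_k^*\cdots K_1^*)\zeta\|_2^2\ge\|H^k\zeta\|_2^2\ge(1-\delta)^{2k}\|E\zeta\|_2^2.
\]
Finally $\|E\zeta\|_2\ge|\langle\zeta,Ep\rangle|\ge|\langle\zeta,p\rangle|-\delta\|\zeta\|_2$.
\end{proof}

\section{Operator valued measures on a boundary}

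We now prove an opposing estimate when $\cA$ is amenable. The hypothesis concerns a random walk on $\Lambda$.

\begin{enumerate}
\item[\textbf{(C2)}] There are a compact metrizable $\Gamma$-space $X$, a finitely supported symmetric probability measure $\mu$ on $\Lambda$ giving mass at least $\frac12$ to the identity, and constants $\beta,D>0$, with the following property. For all large $l$ one can assign to each $h\in\Lambda$ a Borel set $U_{l,h}\subseteq X$ and a set $S_{l,h}\subseteq\Gamma$ so that
\begin{enumerate}
\item[(a)] $\mu^{*l}\{h: hx\notin U_{l,h}\}\le e^{-\beta l}$ for each $x\in X$;
\item[(b)] $\mu^{*l}\{h: g\notin S_{l,h}\}\le e^{-\beta l}$ for each $g\in\Gamma$;
\item[(c)] if $F\subseteq\Gamma$ is finite and $k\ge1$, then each point of $X$ lies in $gU_{l,h}$ for at most $C_Fk^De^{Dl}$ elements $g\in S_{l,h}\cap F^k$, where $C_F$ depends only on $F$.
\end{enumerate}
\end{enumerate}

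In the examples, $U_{l,h}$ is a small neighbourhood of the attracting point of $h$, and $S_{l,h}$ consists of the elements whose repelling set avoids this neighbourhood. The sets $gU_{l,h}$ are the shadows mentioned in the introduction.

\begin{lemma}\label{povm}
Let $\cA$ be amenable and let $X$ be a compact metrizable $\Gamma$-space. There are positive operators $T(U)$ on $L^2(\cM)$, indexed by the Borel sets of $X$ and countably additive in the weak operator topology, such that $T(X)=1$ and
\begin{equation}\label{Tprops}
u_gT(U)u_g^*=T(gU),\qquad T(U)(b\zeta a)=b\,(T(U)\zeta)\,a
\end{equation}
for all $g\in\Gamma$, $b\in\cB$, $a\in\cA$ and $\zeta\in L^2(\cM)$.
\end{lemma}

\begin{proof}
The commutant of the right action of $\cA\oplus\mathbb C(1-p)$ on $L^2(\cM)$ is injective, so it is the range of a conditional expectation $\Psi$ defined on $B(L^2(\cM))$. This commutant contains $\cM$, and hence $\Psi$ is an $\cM$-bimodule map. Fix $x_0\in X$. For $f\in C(X)$, let $T(f)$ be the image under $\Psi$ of the function $g\mapsto f(gx_0)$ in $\ell^\infty(\Gamma)$. Then $T$ is positive and unital, $u_gT(f)u_g^*=T(f\circ g^{-1})$, and $T(f)$ commutes with the left action of $\cB$ and the right action of $\cA$. Represent each functional $f\mapsto\langle T(f)\zeta,\zeta'\rangle$ by a Borel measure. This defines the operators $T(U)$, and \eqref{Tprops} follows from uniqueness of the representing measures.
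\end{proof}

For $m$ in the linear span of $\cG$, let $\ell(m)$ be the infimum of $\sum_j|t_j|$ over all expressions $m=\sum_jt_jw_j$ with $w_j\in\cG$. This quantity is subadditive and submultiplicative.

\begin{lemma}\label{basic}
Let $T$ be as in Lemma~\ref{povm}, let $F\subseteq\Gamma$ be finite, and let $V\subseteq\cB$ be a finite dimensional invariant subspace. Let $\Phi=\av\,c\otimes\bar v$, where $v\in U(\cA)$ and $c=\sum_{g\in F}u_gc_g$ is a contraction with $c_g\in V$. Suppose that $U\subseteq X$ is a Borel set, that $S\subseteq F$, and that each point lies in $gU$ for at most $J$ elements $g\in S$. Then, for all contractions $x,y\in\cM$ and $m\in\operatorname{span}\cG$,
\begin{equation}\label{three}
|\langle\pi(\Phi)(ym^*),x\rangle|\le\|y-T(U)y\|_2+\Big(\av\sum_{g\in F\setminus S}\|c_g\|_2^2\Big)^{1/2}+\ell(m)\,(J\dim V)^{1/2}\|\Phi\|_2.
\end{equation}
\end{lemma}

\begin{proof}
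Put $\eta=T(U)y$, a vector of norm at most $1$. Write $c=c'+c''$, where $c'=\sum_{g\in S}u_gc_g$. We must estimate $\av\langle cym^*v^*,x\rangle$, and we split it using
\[
cy=c(y-\eta)+c''\eta+c'\eta.
\]
The first part contributes at most $\|y-\eta\|_2$. For the second,
\[
|\langle c''\eta m^*v^*,x\rangle|=|\langle\eta,(c'')^*xvm\rangle|\le\|c''\|_2,
\]
since $xvm$ is a contraction. Averaging gives the second term of \eqref{three}.

For the third part it suffices, by linearity, to replace $m$ by a single $w\in\cG$. Write $a^w=w^*aw\in\cA$ for $a\in\cA$, so that $w^*v^*=(v^w)^*w^*$. By \eqref{Tprops},
\[
\av\langle c'\eta w^*v^*,x\rangle=\Big\langle\sum_{g\in S}u_gT(U)\eta_g,\ xw\Big\rangle,\qquad\text{where }\eta_g=\av\,c_gy(v^w)^*.
\]
The row operator $(u_gT(U))_{g\in S}$ has norm at most $J^{1/2}$, because
\[
\sum_{g\in S}u_gT(U)^2u_g^*\le\sum_{g\in S}T(gU)\le J.
\]
It remains to show that $\sum_g\|\eta_g\|_2^2\le(\dim V)\|\Phi\|_2^2$. Take an orthonormal basis $(b_j)$ of $V$ and put $a_{g,j}=\av\,\overline{\langle c_g,b_j\rangle}\,v\in\cA$. Then
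\[
\Phi=\sum_{g,j}u_gb_j\otimes\overline{a_{g,j}},\qquad \eta_g=\sum_jb_jy(a_{g,j}^w)^*.
\]
The first formula gives $\|\Phi\|_2^2=\sum_{g,j}\|a_{g,j}\|_2^2$. The second, together with Lemma~\ref{coeff}(i), gives $\|\eta_g\|_2^2\le(\dim V)\sum_j\|a_{g,j}\|_2^2$.
\end{proof}

We shall apply this with $y=u_h\xi_j$ for a long random product $h$, which makes the first two terms of \eqref{three} exponentially small. To keep $\ell(m)$ under control, the factors of $h$ must be approximated in $\operatorname{span}\cG$ one at a time, and the errors then accumulate. A polynomial combination of walks of different lengths corrects them.

\begin{proposition}\label{upper}
Suppose that \textup{\textbf{(C2)}} holds and that $\cA$ is amenable. For each $\vp>0$ there are a constant $L$ and, for all large $N$, rows $\eta_N=(\eta_{N,i})\in M_{1,n}(\cM p)$, with the following properties.
\begin{enumerate}
\item[(i)] $\|\eta_N-\xi\|_2\le\vp$, $\|\eta_N\|_2\le1$ and $\|\eta_N\|\le e^{\beta N/16}$.
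\item[(ii)] For each finite set $\cF$ of contractions in $\cM_0$ there is a constant $C$, independent of $N$, such that
\[
|\langle\pi(\Phi)\eta_{N,i},x\rangle|\le\big(2ne^{-3\beta N/16}+Ck^CL^N\|\Phi\|_2\big)\|x\|
\]
for all $k\ge1$, $\Phi\in\cC(\cF,k)$, $x\in\cM$ and $1\le i\le n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Rows are given the Hilbert space norm $\|\eta\|_2^2=\sum_i\|\eta_i\|_2^2$, so that $\|\xi\|_2\le1$. Choose $\theta\in(0,\frac12)$ with $(2e/\theta)^\theta\le e^{\beta/16}$. We have $u_s\xi\varphi(u_s)^*=\xi$ by \eqref{xi}, and $\operatorname{span}\cG$ is a weakly dense $*$-subalgebra of $\cP$. So Kaplansky's theorem gives contractions $m_s\in M_n(\operatorname{span}\cG)$, for $s$ in the support of $\mu$, with
\[
m_{s^{-1}}=m_s^*,\qquad\|u_s\xi m_s^*-\xi\|_2\le\theta\vp.
\]
When $s$ is the identity we take $m_s$ to be the unit of $M_n(\cP)$. Define an operator on $M_{1,n}(L^2(\cM)p)$ by
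\[
W\eta=\sum_s\mu(s)\,u_s\eta m_s^*.
\]
The assumptions on $\mu$ give $0\le W\le1$, and $\|W\xi-\xi\|_2\le\theta\vp$. For independent $s_1,\dots,s_l$ with law $\mu$, put $h=s_1\cdots s_l$ and $m=m_{s_1}\cdots m_{s_l}$. Then $W^l\xi=\av\,u_h\xi m^*$ is a contraction, with entries
\begin{equation}\label{Wl}
(W^l\xi)_i=\sum_{j=1}^n\av\,u_h\xi_j(m_{ij})^*.
\end{equation}
Each $m_{ij}$ is a contraction, and $\ell(m_{ij})\le L_0^l$ for a constant $L_0\ge1$ depending only on the $m_s$.

Let $\cF$ and $\Phi\in\cC(\cF,k)$ be given, and take $F$, $d$ and $V_k$ from Lemma~\ref{coeff}(ii). Apply Lemma~\ref{basic} to each term of \eqref{Wl}, with $F^k$, $V_k$, $y=u_h\xi_j$, $U=U_{l,h}$ and $S=S_{l,h}\cap F^k$. The measure $\omega_j=\langle T(\cdot)\xi_j,\xi_j\rangle$ has mass at most $1$, and
\[
\|y-T(U)y\|_2^2\le\langle T(X\setminus U)u_h\xi_j,u_h\xi_j\rangle=\omega_j\{z\in X: hz\notin U_{l,h}\}.
\]
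By \textbf{(C2)}(a), the first term of \eqref{three} has mean at most $e^{-\beta l/2}$ as $h$ varies. By \textbf{(C2)}(b) the same is true of the second term, since $\sum_g\|c_g\|_2^2\le1$. Using \textbf{(C2)}(c) for the third term, we obtain
\begin{equation}\label{onel}
|\langle\pi(\Phi)(W^l\xi)_i,x\rangle|\le n\Big(2e^{-\beta l/2}+L_0^l\big(C_Fk^De^{Dl}(k+1)^d\big)^{1/2}\|\Phi\|_2\Big)\|x\|.
\end{equation}

Now consider the polynomial
\begin{equation}
P_N(t)=\sum_{0\le j\le\theta N}\binom Nj(1-t)^jt^{N-j}.
\end{equation}
For $0\le t\le1$, it is the probability of at most $\theta N$ failures in $N$ independent trials with success probability $t$. So $0\le P_N(t)\le1$, and Markov's inequality gives $1-P_N(t)\le(1-t)/\theta$. Only powers $t^l$ with $N/2\le l\le N$ occur in $P_N$. The sum of the moduli of its coefficients is at most
\[
\sum_{j\le\theta N}\binom Nj2^j\le(2/\theta)^{\theta N}(1+\theta)^N\le e^{\beta N/16}.
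\]
Put $\eta_N=P_N(W)\xi$. The first two inequalities in (i) follow from the spectral theorem, and the third from the bound on the coefficients. Summing \eqref{onel} against these coefficients gives (ii), with $L=L_0e^{D/2+\beta/16}$.
\end{proof}

\begin{theorem}\label{criterion}
Let $\Lambda\subseteq\Gamma$ satisfy \textup{\textbf{(C1)}} and \textup{\textbf{(C2)}}. Let $\cA\subseteq p\cM p$ be an amenable von Neumann subalgebra, and let $\cP$ be generated by its normalizer in $p\cM p$. If $\VN(\Lambda)\prec\cP$, then $\cA\prec\cB$.
\end{theorem}

\begin{proof}
Suppose that $\cA\not\prec\cB$, and make the reduction \eqref{support}. Choose an index $i$ and a contraction $b\in\cM_0$ with $t=|\tr(b\xi_i)|>0$. Apply Proposition~\ref{upper} with $\vp=t/3$ to obtain $L$ and $\eta_N$. Then choose an integer $r\ge1$, and after that $\delta\in(0,t/3)$, so that
\begin{equation}\label{choice}
Le^{\beta/16}(15/16)^r\le e^{-\beta/8}<(1-\delta)^{2r}.
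\end{equation}
Let $\cF$ and $\Phi_k$ be given by Proposition~\ref{lower} for this $\delta$. Put $k=rN$ and $\zeta_N=b\eta_{N,i}$.

Since $\xi_ip=\xi_i$, we have $|\langle\zeta_N,p\rangle|\ge2t/3$. Also $\|\zeta_N\|_2\le1$. So \eqref{signal} gives
\begin{equation}\label{low}
\langle\pi(\Phi_k)\zeta_N,\zeta_N\rangle\ge\tfrac19t^2(1-\delta)^{2rN}.
\end{equation}
On the other hand, $\Phi=\Phi_k(b\otimes\bar p)$ lies in $\cC(\cF\cup\{b\},2k+1)$. It satisfies $\|\Phi\|_2\le(15/16)^k$ and $\pi(\Phi)\eta_{N,i}=\pi(\Phi_k)\zeta_N$. Apply Proposition~\ref{upper}(ii) with $x=\zeta_N$, whose operator norm is at most $e^{\beta N/16}$. By the first inequality in \eqref{choice},
\begin{equation}\label{up}
\langle\pi(\Phi_k)\zeta_N,\zeta_N\rangle\le\big(2n+C(2rN+1)^C\big)e^{-\beta N/8}.
\end{equation}
By the second, \eqref{low} and \eqref{up} are incompatible for large $N$.
\end{proof}

\section{Groups acting on flag manifolds}

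Let $G=\prod_i\mathbf G_i(\mathbb K_i)$ be a finite product, where each $\mathbb K_i$ is a local field of characteristic zero and $\mathbf G_i$ is a nontrivial connected semisimple algebraic group over $\mathbb K_i$. We call a subgroup of $G$ \emph{Zariski dense} if its projection to each $\mathbf G_i$ is Zariski dense. We shall verify \textbf{(C1)} and \textbf{(C2)} for such subgroups when they are discrete.

We first collect the structure theory that is needed; see \cite{BQ,Bor,Ti1}. In each $\mathbf G_i$ fix a maximal split torus and a minimal parabolic subgroup containing it. Let $\Delta$ be the disjoint union of the resulting sets of simple restricted roots.

\begin{enumerate}
\item[\textbf{(G1)}] For $\alpha\in\Delta$, the corresponding factor has an irreducible algebraic representation $\rho_\alpha$ on a space $V_\alpha$, of dimension at least two, with the following property. Its highest restricted weight $\chi_\alpha$ has multiplicity one and is a positive multiple of the fundamental weight of $\alpha$. Every other weight is $\chi_\alpha-\alpha$ minus a nonnegative combination of simple roots. We regard $\rho_\alpha$ as a representation of $G$. Let $e_\alpha$ be a highest weight vector, and let $f_\alpha$ be a nonzero linear form vanishing on the other weight spaces.
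\item[\textbf{(G2)}] For $\Theta\subseteq\Delta$, the common stabilizer $Q$ of the lines through $e_\alpha$, $\alpha\in\Theta$, is a parabolic subgroup, and $G/Q$ is compact. Let $U^-$ be the unipotent radical of the opposite parabolic subgroup. The big cell $U^-Q$ is the set of $g$ for which the numbers $f_\alpha(\rho_\alpha(g)e_\alpha)$, $\alpha\in\Theta$, are all nonzero. In each factor, the $U^-$-component of such a $g$ is a polynomial function of $g$ and the reciprocals of these numbers.
\item[\textbf{(G3)}] Choose elements $a_\alpha$ of the split tori with $|\alpha(a_\alpha)|>1$ and $\alpha'(a_\alpha)=1$ for $\alpha'\neq\alpha$. By the Cartan decomposition, there is a compact set $K\subseteq G$ such that each $g\in G$ can be written as $\kappa a\kappa'$, where $\kappa,\kappa'\in K$ and $a=\prod_\alpha a_\alpha^{n_\alpha}$ with integers $n_\alpha\ge0$.
\end{enumerate}

Choose a basis of each $V_\alpha$. Give $V_\alpha$ and $\bigwedge^2V_\alpha$ the associated euclidean or hermitian norms in the archimedean case, and the maximum norms otherwise. For lines $[v],[v']$ and a nonzero linear form $f$, put
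\[
d([v],[v'])=\frac{\|v\wedge v'\|}{\|v\|\,\|v'\|},\qquad d([v],f)=\frac{|f(v)|}{\|f\|\,\|v\|}.
\]
The first is a metric on $\mathbb P(V_\alpha)$, and the second is the distance from $[v]$ to $\mathbb P(\ker f)$.

A linear group is \emph{proximal} if one of its elements has a simple eigenvalue of modulus greater than all its other eigenvalues. It is \emph{strongly irreducible} if all its finite index subgroups are irreducible. We use the large deviation estimates of Le Page and Guivarc'h, in the form given by \cite[Proposition 14.3]{BQ} together with simplicity of the top Lyapunov exponent.

\begin{enumerate}
\item[\textbf{(G4)}] Let $\mu$ be a finitely supported symmetric probability measure on $\mathrm{GL}(V)$ whose support generates a proximal, strongly irreducible group. For each sufficiently small $\vp>0$ there is $\beta>0$ such that, for all large $l$,
\[
\mu^{*l}\{h: d(hx,hx')>e^{-2\vp l}\}\le e^{-\beta l},\qquad
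\mu^{*l}\{h: d(hx,f)<e^{-\vp l}\}\le e^{-\beta l},
\]
uniformly in $x,x'\in\mathbb P(V)$ and in the nonzero linear form $f$.
\end{enumerate}

For the rest of the section $\Gamma$ is a Zariski dense discrete subgroup of $G$. As the $\mathbf G_i$ are connected, every Zariski dense subgroup acts strongly irreducibly on each $V_\alpha$. Define
\begin{equation}
\gamma_\alpha(g)=\log\frac{\|\rho_\alpha(g)\|^2}{\|\bigwedge^2\rho_\alpha(g)\|}\ge0.
\end{equation}
This changes by a bounded amount when $g$ is multiplied on either side by an element of a compact set. Let $\Theta$ be the set of $\alpha$ for which $\gamma_\alpha$ is unbounded on $\Gamma$.

\begin{lemma}\label{theta}
The set $\Theta$ is nonempty, $\sum_{\alpha\in\Theta}\gamma_\alpha(g)\to\infty$ as $g\to\infty$ in $\Gamma$, and $\rho_\alpha(\Gamma)$ is proximal for $\alpha\in\Theta$. Moreover, after enlarging $K$, each $g\in\Gamma$ can be written
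\begin{equation}\label{cartan}
g=\kappa_ga_g\kappa_g',\qquad\kappa_g,\kappa_g'\in K,\qquad a_g=\prod_{\alpha\in\Theta}a_\alpha^{n_\alpha(g)},
\end{equation}
where $0\le n_\alpha(g)\le C(1+\gamma_\alpha(g))$ for a constant $C$.
\end{lemma}

\begin{proof}
For $a$ as in \textbf{(G3)}, the description of the weights in \textbf{(G1)} gives $\gamma_\alpha(a)\ge n_\alpha\log|\alpha(a_\alpha)|-O(1)$. Hence $n_\alpha\le C(1+\gamma_\alpha(g))$ whenever $g=\kappa a\kappa'$. For $g\in\Gamma$ the exponents $n_\alpha$ with $\alpha\notin\Theta$ are therefore bounded, and the corresponding factors can be absorbed into $K$. This proves \eqref{cartan}. The first two assertions follow, since $\Gamma$ is infinite and discrete.

If $\alpha\in\Theta$, choose $g_j\in\Gamma$ with $\gamma_\alpha(g_j)\to\infty$. After rescaling and passing to a subsequence, $\rho_\alpha(g_j)$ converges to an operator $A$ of rank one. By irreducibility there is $s\in\Gamma$ such that $\rho_\alpha(s)A$ has nonzero trace. Then $\rho_\alpha(sg_j)$ has a simple dominant eigenvalue for large $j$.
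\end{proof}

Let $Q$ be associated with $\Theta$ as in \textbf{(G2)}, and let $X=G/Q$, with base point $x_0=Q$. For $\alpha\in\Theta$ let $x\mapsto x_\alpha$ be the equivariant map from $X$ to $\mathbb P(V_\alpha)$ taking $x_0$ to $[e_\alpha]$. Fix a decomposition \eqref{cartan} of each $g\in\Gamma$, put $f_{\alpha,g}=f_\alpha\circ\rho_\alpha(\kappa_g')$, and define
\begin{equation}
X_{g,R}=\{x\in X: d(x_\alpha,f_{\alpha,g})\ge1/R\text{ for all }\alpha\in\Theta\},\qquad R\ge2.
\end{equation}

\begin{lemma}\label{shadow}
There is a constant $D$ with the following property. For each finite set $F\subseteq\Gamma$ there is $C_F$ such that, for $k\ge1$ and $R\ge2$, each point of $X$ lies in $gX_{g,R}$ for at most $C_Fk^DR^D$ elements $g\in F^k$.
\end{lemma}

\begin{proof}
Embed each $\mathbf G_i$ in a special linear group so that its split torus is diagonal, and let $|g|$ be the largest modulus of a matrix entry of $g\in G$. We say that an element is \emph{controlled} if $|g|\le R^C$, where $C$ depends only on $G$, $\Gamma$ and the choices above. Inverses and products of controlled elements are controlled, with a larger $C$.

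We need two observations. First,
\begin{equation}\label{contract}
|a_g^{-1}qa_g|\le|q|\quad(q\in Q),\qquad |a_gua_g^{-1}|\le|u|\quad(u\in U^-).
\end{equation}
Indeed, all eigenvalues of $\operatorname{Ad}a_g$ on the Lie algebra of $Q$ have modulus at least $1$. Parabolic subgroups are Zariski connected, so $Q$ preserves each sum of the eigenspaces of $a_g$ whose eigenvalues exceed a given modulus. Conjugating $q$ by $a_g^{-1}$ therefore increases the modulus of no entry. The argument for $U^-$ is the same with the inequalities reversed.

Second, the number of controlled elements of $\Gamma$ is at most a fixed power of $R$. For if $g\ne g'$ are two of them, then $g^{-1}g'$ is at a definite distance from the identity matrix. So the matrices $g$ and $g'$ are separated by a fixed negative power of $R$, and a comparison of volumes in the ambient space of matrices gives the bound.

Now fix $y\in X$, and suppose that $y=gx$ with $g\in\Gamma$ and $x\in X_{g,R}$. Write $x=\kappa x_0$ with $\kappa$ in a fixed compact set. The numbers $|f_\alpha(\rho_\alpha(\kappa_g'\kappa)e_\alpha)|$, $\alpha\in\Theta$, are bounded below by a constant multiple of $1/R$. By \textbf{(G2)}, $\kappa_g'x=ux_0$ for a controlled $u\in U^-$. Put $g_1=\kappa_ga_gua_g^{-1}$ and $g_2=u^{-1}\kappa_g'$. Both are controlled, by \eqref{contract}, and
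\[
g=g_1a_gg_2,\qquad y=g_1x_0.
\]
Suppose that $g'=g_1'a_{g'}g_2'$ is a second such element and that $a_{g'}=a_g$. Then $q=g_1^{-1}g_1'$ is a controlled element of $Q$. By \eqref{contract} again, $g^{-1}g'=g_2^{-1}(a_g^{-1}qa_g)g_2'$ is controlled. So each value of $a_g$ accounts for at most a fixed power of $R$ elements $g$. Finally, for $g\in F^k$ we have $\gamma_\alpha(g)=O(k)$, with a constant depending on $F$. By Lemma~\ref{theta} there are then $O(k^{|\Theta|})$ possible values of $a_g$.
\end{proof}

\begin{lemma}\label{verify}
Let $\Lambda\subseteq\Gamma$ be finitely generated and Zariski dense, with $\rho_\alpha(\Lambda)$ proximal for each $\alpha\in\Theta$. Then \textup{\textbf{(C1)}} and \textup{\textbf{(C2)}} hold.
\end{lemma}

\begin{proof}
Let $\mu$ be a symmetric probability measure whose support is a finite generating set of $\Lambda$, and which gives mass at least $\frac12$ to the identity. Choose $\vp$ and $\beta$ so that \textbf{(G4)} holds in all the representations $\rho_\alpha$, $\alpha\in\Theta$.

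For \textbf{(C2)}, define
\begin{align*}
U_{l,h}&=\{x\in X: d(x_\alpha,(hx_0)_\alpha)\le e^{-2\vp l}\text{ for all }\alpha\in\Theta\},\\
S_{l,h}&=\{g\in\Gamma: d((hx_0)_\alpha,f_{\alpha,g})\ge e^{-\vp l}\text{ for all }\alpha\in\Theta\}.
\end{align*}
Parts (a) and (b) follow from \textbf{(G4)}, after decreasing $\beta$. For large $l$ we have $e^{-\vp l}-e^{-2\vp l}\ge e^{-2\vp l}$. So $U_{l,h}\subseteq X_{g,R}$ for $g\in S_{l,h}$, where $R=e^{2\vp l}$. Lemma~\ref{shadow} now gives (c).

For \textbf{(C1)}, let $Z$ be the disjoint union of the spaces $\mathbb P(V_\alpha)$, $\alpha\in\Theta$. If $\nu$ were a $\Lambda$-invariant probability measure on one of them, the first estimate in \textbf{(G4)} would force $\nu\times\nu$ to be carried by the diagonal. Then $\nu$ would be a point mass, contradicting irreducibility. So $Z$ has no $\Lambda$-invariant probability measure.

For $g\in\Gamma$ choose a unit vector $v$ at which $\rho_\alpha(g)$ attains its norm, and put $z_\alpha(g)=[\rho_\alpha(g)v]$. Let $\nu_g$ be the probability measure on $Z$ giving the points $z_\alpha(g)$, $\alpha\in\Theta$, masses proportional to $1+\gamma_\alpha(g)$. Fix $s,t\in\Gamma$. The lines $z_\alpha(sgt)$ and $sz_\alpha(g)$ are spanned by images under $\rho_\alpha(sg)$ of vectors of bounded norm, and both images have norm comparable to $\|\rho_\alpha(g)\|$. Hence
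\[
d\big(z_\alpha(sgt),sz_\alpha(g)\big)=O\big(e^{-\gamma_\alpha(g)}\big).
\]
Also $\gamma_\alpha(sgt)-\gamma_\alpha(g)$ and $(1+\gamma_\alpha(g))e^{-\gamma_\alpha(g)}$ are bounded. For a Lipschitz function $f$ on $Z$ it follows that
\[
\nu_{sgt}(f)-\nu_g(f\circ s)=O\Big(\Big(\sum_{\alpha\in\Theta}(1+\gamma_\alpha(g))\Big)^{-1}\Big).
\]
This tends to zero as $g\to\infty$, by Lemma~\ref{theta}. Lipschitz functions are dense in $C(Z)$, so \textbf{(C1)} holds.
\end{proof}

\begin{theorem}\label{main}
Let $\Gamma$ be a Zariski dense discrete subgroup of $G$, with an ergodic compact action on $Y$, and let $\cM=L^\infty(Y)\rtimes\Gamma$. Let $\cA\subseteq p\cM p$ be an amenable von Neumann subalgebra, and let $\cP$ be generated by its normalizer in $p\cM p$. If $\VN(\Gamma)\prec\cP$, then $\cA\prec L^\infty(Y)$.

When every $\mathbb K_i$ is $\RR$, the conclusion holds as soon as $\VN(\Lambda)\prec\cP$ for some Zariski dense subgroup $\Lambda$ of $\Gamma$.
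\end{theorem}

\begin{proof}
For the first assertion put $\Lambda=\Gamma$. In both cases $\rho_\alpha(\Lambda)$ is proximal for $\alpha\in\Theta$. For $\Gamma$ this is Lemma~\ref{theta}. In the real case it holds because a Zariski dense subgroup of a real semisimple group contains a loxodromic element \cite[Chapter 6]{BQ}. By \cite[Theorem 3]{Ti2}, applied in each factor, $\Lambda$ has a finitely generated Zariski dense subgroup. Adjoining one more element for each $\alpha\in\Theta$, we obtain a subgroup $\Lambda_0\subseteq\Lambda$ satisfying the hypotheses of Lemma~\ref{verify}. Since $\VN(\Lambda_0)\prec\cP$, Theorem~\ref{criterion} applies.
\end{proof}

\section{Cartan subalgebras}

We keep the meaning of $G$ from the previous section.

\begin{corollary}\label{nocartan}
Let $\Gamma$ be a Zariski dense discrete subgroup of $G$. Then $\VN(\Gamma)$ has no diffuse amenable regular subalgebra, and in particular no Cartan subalgebra. If $\VN(\Gamma)$ is a factor, then no finite index subfactor of an amplification of $\VN(\Gamma)$ has a Cartan subalgebra.
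\end{corollary}

\begin{proof}
Take $Y$ to be a point, so that $\cM=\VN(\Gamma)$. By (P3), a diffuse algebra $\cA$ satisfies $\cA\not\prec\mathbb C1$. The first assertion therefore follows from Theorem~\ref{main}. Every masa of $\cM$ is diffuse, because $\Gamma$ is infinite.

Now let $\cN$ be a finite index subfactor of an amplification of $\cM$, with a Cartan subalgebra $\cA$. Cutting by a projection of $\cA$ of small trace, we may suppose that $\cN$ has finite index in $p\cM p$. Then $L^2(\cM)p$ has finite dimension over $\cN$, and so $\cM\prec\cN$ by (P2). As $\cN$ is generated by unitaries normalizing $\cA$, this contradicts Theorem~\ref{main}.
\end{proof}

\begin{corollary}\label{unique}
Let $\Gamma$ be a Zariski dense discrete subgroup of $G$, with a free ergodic compact action on $Y$. Then every Cartan subalgebra of $L^\infty(Y)\rtimes\Gamma$ is unitarily conjugate to $L^\infty(Y)$.
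\end{corollary}

\begin{proof}
If $\cA$ is a Cartan subalgebra, then $\cA\prec L^\infty(Y)$ by Theorem~\ref{main}. For two Cartan subalgebras of a type $\mathrm{II}_1$ factor, this relation implies unitary conjugacy \cite[Theorem A.1]{Po1}.
\end{proof}

\begin{example}
\emph{Lattices.} If no $\mathbf G_i$ has an anisotropic almost simple factor, then every lattice of $G$ is Zariski dense, by the Borel--Wang density theorem \cite[Chapter II]{Mar}. It need be neither cocompact nor irreducible. Thus $\VN(\SL_n(\ZZ))$, $\VN(\mathrm{Sp}_{2n}(\ZZ))$ and $\VN(\SL_n(\ZZ[1/p]))$ have no Cartan subalgebra for any $n\ge2$ and any prime $p$. The same is true for the fundamental groups of compact locally symmetric spaces, and for the lattices in $\mathrm{PGL}_3(\QQ_3)$, considered in \cite{RSS}. Corollary~\ref{unique} applies to the translation action of $\SL_n(\ZZ)$ on $\SL_n(\ZZ_p)$.
\end{example}

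\begin{example}
\emph{Matrix groups with algebraic entries.} Let $\mathbf G$ be a nontrivial connected semisimple group over $\overline{\QQ}$, and let $\Gamma\subseteq\mathbf G(\overline{\QQ})$ be finitely generated and Zariski dense. There are a number field $\mathbb K$, over which $\mathbf G$ is defined, and a finite set $S$ of its places, containing the archimedean ones, such that all entries of elements of $\Gamma$ are $S$-integers of $\mathbb K$. Then $\Gamma$ is discrete and Zariski dense in $\prod_{v\in S}\mathbf G(\mathbb K_v)$, and both corollaries apply. For instance, if $\Gamma$ is a finitely generated dense subgroup of $\mathrm{SU}(n)$, $n\ge2$, with algebraic entries, then $L^\infty(\mathrm{SU}(n))\rtimes\Gamma$ has a unique Cartan subalgebra.
\end{example}

\begin{example}
\emph{A nonamenable normalizer.} The group $\SL_3(\ZZ)$ contains $\Lambda=\ZZ^2\rtimes\SL_2(\ZZ)$, and $\cA=\VN(\ZZ^2)$ is a diffuse abelian subalgebra with $\VN(\Lambda)\subseteq N(\cA)''$. So Zariski density of $\Lambda$ in Theorem~\ref{main} cannot be weakened to nonamenability. The normalizer does not act weakly compactly on this algebra \cite{Oza}. Thus the first step of the method of \cite{OP} fails for amenable subalgebras of $\VN(\SL_3(\ZZ))$.
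\end{example}

\end{document}
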